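\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Oscillating Dirichlet data in domains of finite type]{A short proof of homogenization of oscillating Dirichlet data in domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

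\begin{abstract}
We give a short proof of Zhuge's homogenization theorem for periodic elliptic systems with oscillating Dirichlet data in a smooth domain of type $k$. The proof uses no Diophantine condition, no Calder\'on--Zygmund decomposition and no expansion of the Poisson kernel. It also strengthens the theorem: the homogenized boundary data are Lipschitz, and the error in $L^2$ is $O(\e^{1/k}\ln(1/\e))$. The exponent $1/k$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded smooth domain with outer unit normal $n(x)$. We study the behavior, as $\e\to0$, of the solution $u_\e:\Omega\to\R^m$ of
\begin{equation}\label{eq_ue}
\left\{
\begin{aligned}
\cL_\e u_\e:=-\dv\big(A(x/\e)\nabla u_\e\big)&=0 &\quad&\text{in }\Omega,\\
u_\e&=f(x,x/\e)&&\text{on }\partial\Omega.
\end{aligned}
\right.
\end{equation}
Each $A(y)$ is a linear map, not necessarily symmetric, on the space of $m\times d$ matrices. We assume ellipticity,
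\begin{equation}\label{cdn_ell}
\lambda|Q|^2\le A(y)Q\cdot Q\le\lambda^{-1}|Q|^2\qquad\text{for all }Q\in\R^{m\times d},
\end{equation}
with $\lambda\in(0,1)$. We also assume periodicity and smoothness: with $\T^d=\R^d/\Z^d$,
\begin{equation}\label{cdn_smooth}
A\in C^\infty(\T^d),\qquad f\in C^\infty(\partial\Omega\times\T^d).
\end{equation}

The question goes back to \cite{BLP}. For strictly convex $\Omega$, G\'erard-Varet and Masmoudi \cite{GM12} showed that $u_\e$ converges in $L^2$, at an algebraic rate, to the solution of
\begin{equation}\label{eq_u0}
-\dv(\widehat A\nabla u_0)=0\quad\text{in }\Omega,\qquad u_0=\bar f\quad\text{on }\partial\Omega.
\end{equation}
Here $\widehat A$ is the homogenized matrix, and $\bar f$ is determined by boundary layers in half-spaces. Armstrong, Kuusi, Mourrat and Prange \cite{AKMP} and Shen and Zhuge \cite{SZ18} raised the rate to $\e^{1/2-\delta}$ for $d\ge3$ and $\e^{1/4-\delta}$ for $d=2$. Zhuge \cite{Z} then replaced convexity by the following condition.

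\begin{definition}
For $x_0\in\partial\Omega$, write $\partial\Omega$ near $x_0$ as the graph of a function $\Phi$ over its tangent plane, so that $\Phi(0)=0$ and $\nabla\Phi(0)=0$. The domain is of \emph{type $k$}, $k\ge2$, if for every $x_0$ there is a multi-index $\alpha$ with $2\le|\alpha|\le k$ and $\partial^\alpha\Phi(0)\ne0$.
\end{definition}

The main theorem of that paper, \cite[Theorem 1.3]{Z}, asserts that in a domain of type $k$ there is a function $\bar f$ such that
\begin{equation}\label{est_Z}
\bar f\in W^{1,q}\cap L^\infty(\partial\Omega)\ \text{ for }q<q^*,\qquad
\norm{u_\e-u_0}_{L^2(\Omega)}\le C_\delta\,\e^{\alpha^*/2-\delta}\ \text{ for }\delta>0.
\end{equation}
The exponents are $q^*=(d-1)/(2\gamma-1)$ and
\[
\alpha^*=\max_{1/2\le s\le1}\min\Big\{s,\ 4(s-\tfrac12),\ (d-1)(s-\tfrac12),\ \frac{(1-s)(d-1)}{\gamma-1},\ \frac{s(d-1)}{1+\gamma}\Big\},
\]
where $\gamma=(d-1)(k-1)$ and the fourth entry is omitted if $\gamma=1$. Using the third entry for $s\le(1+\gamma)/(2\gamma)$ and the fourth for larger $s$, we see that
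\begin{equation}\label{est_alpha}
\alpha^*\le\min\Big\{1,\frac{d-1}{2\gamma}\Big\}.
\end{equation}
Shen and Zhuge \cite{SZ20} later showed that $\bar f\in W^{1,q}$ for all $q<\infty$. H\"older continuity was also obtained by Feldman and Zhang \cite{FZ}.

The purpose of this paper is to give a much shorter proof of \eqref{est_Z}, in the following stronger form.

\begin{theorem}\label{thm_main}
Let $\Omega$ be a bounded smooth domain of type $k$, and assume \eqref{cdn_ell} and \eqref{cdn_smooth}. There is a Lipschitz function $\bar f$ on $\partial\Omega$ such that the solutions of \eqref{eq_ue} and \eqref{eq_u0} satisfy
\[
\norm{u_\e-u_0}_{L^2(\Omega)}\le C\e^{1/k}\ln(1/\e)\qquad\text{for }0<\e\le1/2,
\]
where $C$ depends only on $d,m,k,A,f$ and $\Omega$.
\end{theorem}

This contains \eqref{est_Z}, since \eqref{est_alpha} gives $\alpha^*/2\le1/(4(k-1))\le1/(2k)$. The exponent $1/k$ is optimal (Remark \ref{rmk_sharp}); finding the optimal rate was posed as a problem in \cite{Z}. To our knowledge, this rate and the Lipschitz continuity of $\bar f$ are both new.

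Theorem \ref{thm_main} comes from an estimate that holds in every smooth domain. Put $e_\xi(\theta)=e^{2\pi i\xi\cdot\theta}$ for $\xi\in\Z^d$.

\begin{theorem}\label{thm_general}
Let $\Omega$ be any bounded smooth domain, and assume \eqref{cdn_ell} and \eqref{cdn_smooth}. The function $\bar f$ defined in \eqref{eq_barf} is Lipschitz, and for all $N\ge1$ and $0<\e\le1/2$,
\begin{equation}\label{est_general}
\norm{u_\e-u_0}_{L^2(\Omega)}\le C\sqrt\e\,\ln(1/\e)+C_N\sum_{\xi\ne0}|\xi|^{-N}\norm{e_\xi(\cdot/\e)}_{H^{-1/2}(\partial\Omega)}.
\end{equation}
\end{theorem}

The geometry of $\Omega$ thus enters only through the norms of plane waves on its boundary. Theorem \ref{thm_general} also yields the more general result \cite[Theorem 1.4]{Z}; see Remark \ref{rmk_Dioph}.

Let us compare the proofs. The argument of \cite{Z} starts from the expansion of the Poisson kernel in \cite{KLS}. It decomposes $\partial\Omega$ by a stopping time according to the Diophantine quality of the normal, applies a quantitative ergodic theorem on each piece, and uses a weighted inequality from \cite{SZ18} to control the variation of $\bar f$. Much of this compensates for the poor known dependence of the boundary layer on the normal. We show that the needed dependence is in fact Lipschitz. There are three steps.
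\begin{enumerate}
\item The gradient of a half-space boundary layer is integrable in the distance $t$ to the boundary, \emph{uniformly in the normal} (Lemma \ref{lem_key}). The reason is that a Fourier mode with tangential frequency $\ell$ matters only near $t=1/\ell$, where it contributes $O(1)$ whatever the value of $\ell$. No small divisor appears.
\item Green's formula then shows that the Dirichlet-to-Neumann map is Lipschitz in the normal (Proposition \ref{prop_Lip}).
\item Testing \eqref{eq_ue} against one explicit function gives \eqref{est_general}.
\end{enumerate}
Beyond classical elliptic theory, we use only the Avellaneda--Lin estimates (Theorem \ref{thm_AL}) and van der Corput's lemma in one variable.

Several ingredients are borrowed. The lifting of half-space problems to $\T^d\times(0,\infty)$ is due to G\'erard-Varet and Masmoudi \cite{GM11,GM12}. The version we use, with coefficients independent of $t$, appears in Moskow \cite{M}. The formula for $\bar f$ comes from \cite{P,AKMP}. Bounds like those of Lemma \ref{lem_lift}, and the idea of comparing the lifted problems for two normals, are in \cite{GM12,AKMP,SZ18,SZ20}; of these \cite{SZ20} is the closest to Section \ref{sec_half}. Step (3) combines oscillating test functions \cite{MT} with the duality argument for $L^2$ rates (see \cite{Su}). Fourier series and oscillatory integrals were applied to non-oscillating operators in \cite{ASS} and \cite[Section 3]{Z}, and to Robin problems in \cite{GZ}. Treating a solution and its derivative together as a triangular system is a folklore device.

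Section \ref{sec_pre} collects the known estimates. Section \ref{sec_osc} bounds plane waves on hypersurfaces of finite type, and Section \ref{sec_half} treats the half-space problem. The two theorems are proved in Section \ref{sec_proof}.

\section{Preliminaries}\label{sec_pre}

Gradients of $\R^m$-valued functions are $m\times d$ matrices, and $A^*$ is the adjoint of $A$. For $w\in\R^m$ and $n\in\R^d$ we write $w\otimes n=wn^T$. Linear operators are extended to complex-valued data by linearity. We put $\rho(x)=\dist(x,\partial\Omega)$.

A coefficient $A\in C^\infty(\T^d)$ is \emph{admissible} if it satisfies \eqref{cdn_ell} for some $m$ and $\lambda$. Constants depend on $A$ only through $d,m,\lambda$ and a bound on finitely many derivatives. They never depend on $\e$ or on the choice of a half-space.

\begin{theorem}\label{thm_AL}
Let $A$ be admissible.
\begin{enumerate}
\item[(a)] If $\cL_\e u=0$ in $B(x,r)$, then $|\nabla u(x)|\le Cr^{-1}\sup_{B(x,r)}|u|$.
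\item[(b)] If $u\in C^\infty(\overline\Omega)$ and $\cL_\e u=0$ in $\Omega$, then $\sup_\Omega|u|\le C_\Omega\sup_{\partial\Omega}|u|$.
\item[(c)] Let $H$ be a half-space and let $g$ be bounded and continuous on $\partial H$. There is a unique bounded $v\in C(\overline H)\cap C^\infty(H)$ with $\cL_1v=0$ in $H$ and $v=g$ on $\partial H$. It satisfies
\[
|v(y)|\le C\int_{\partial H}\frac{\dist(y,\partial H)}{|y-y'|^d}\,|g(y')|\,d\sigma(y').
\]
\end{enumerate}
\end{theorem}

Parts (a) and (b) are due to Avellaneda and Lin \cite{AL}. Part (c) is the half-space form of their Poisson kernel bound; see \cite[Proposition 2.5]{GM12} or \cite[Theorem 2.1]{SZ20}.

Parts (a) and (b) give $|u_\e|\le C$ and $|\nabla u_\e|\le C/\rho$. Schauder estimates on balls of radius $\e$ give $|\nabla u_\e|\le C/\e$. Hence
\begin{equation}\label{est_ue}
|u_\e|\le C,\qquad|\nabla u_\e|\le\frac C{\e+\rho}\qquad\text{in }\Omega.
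\end{equation}

\begin{lemma}\label{lem_half}
Let $v$ be as in Theorem \ref{thm_AL}(c), where $g$ is smooth with bounded derivatives. Put $t=\dist(y,\partial H)$ and $[g]_\beta=\sup|g(y')-g(y'')|/|y'-y''|^\beta$. For $0\le\beta<1$ and $l\ge1$,
\[
\norm v_\infty\le C\norm g_\infty,\qquad|\nabla v(y)|\le Ct^{\beta-1}[g]_\beta,\qquad\norm{\nabla^lv}_\infty\le C\norm g_{C^{l+1}}.
\]
\end{lemma}

\begin{proof}
The first bound is immediate from (c). Let $\hat y$ be the projection of $y$ on $\partial H$. Applying (c) to $v-g(\hat y)$, we get on $B(y,t/2)$
\[
|v-g(\hat y)|\le C[g]_\beta\int_{\partial H}\frac{t\,|y'-\hat y|^\beta}{(t+|y'-\hat y|)^d}\,d\sigma(y')\le Ct^\beta[g]_\beta.
\]
The second bound now follows from (a). With $\beta>1/2$ it shows that $v\in H^1_{\rm loc}(\overline H)$, so Schauder estimates on unit balls give the third.
\end{proof}

Finally we recall the correctors, which we need only for $A^*$. Let $E_a$, $1\le a\le md$, be the standard basis of $\R^{m\times d}$. There are $\chi_a\in C^\infty(\T^d;\R^m)$ such that
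\[
B_a:=A^*(E_a+\nabla\chi_a)\quad\text{satisfies}\quad\dv B_a=0,\qquad\int_{\T^d}B_a=\widehat A^*E_a,
\]
and $\widehat A$ is elliptic \cite{BLP}. Let $\Delta h_{a,i}$ be the $i$-th column of $B_a-\widehat A^*E_a$, with $h_{a,i}$ periodic. Then $\sum_i\partial_ih_{a,i}$ is harmonic on $\T^d$, hence constant. So the usual flux correctors $b_{a,li}=\partial_lh_{a,i}-\partial_ih_{a,l}$ satisfy
\begin{equation}\label{eq_flux}
b_{a,li}=-b_{a,il},\qquad\sum_l\partial_lb_{a,li}=\text{the $i$-th column of }B_a-\widehat A^*E_a.
\end{equation}

\section{Plane waves on hypersurfaces of finite type}\label{sec_osc}

Let $P$ be real and smooth with $|P^{(j)}|\ge c>0$ on a bounded interval $I$, and let $\psi\in C_c^\infty(I)$. Van der Corput's lemma states that
\begin{equation}\label{est_vdC}
\Big|\int_Ie^{iLP}\psi\Big|\le CL^{-1/j}\norm\psi_{C^1}\qquad(L\ge1).
\end{equation}
For $j\ge2$ the constant depends only on $j,c,|I|$; see \cite[VIII.1.2]{Stein}. For $j=1$ the estimate is an integration by parts, and $C$ also depends on $\sup|P''|$.

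\begin{proposition}\label{prop_osc}
If $\Omega$ is of type $k$, then for all $\nu\in\bS^{d-1}$ and $L\ge2$,
\[
\norm{e^{iL\nu\cdot x}}_{H^{-1/2}(\partial\Omega)}\le CL^{-1/k}(\ln L)^{1/2}.
\]
\end{proposition}

\begin{proof}
Fix $\nu_0\in\bS^{d-1}$ and $x_0\in\partial\Omega$. In the graph coordinates $y\in\R^{d-1}$ at $x_0$, the phase $\nu\cdot x$ equals $P_\nu(y)=\nu'\cdot y+\nu_d\Phi(y)$ up to a constant. If $\nu_0'\ne0$, then $\nabla P_{\nu_0}(0)\neq0$. Otherwise $P_{\nu_0}=\pm\Phi$. In both cases the homogeneous Taylor term of $P_{\nu_0}$ of some degree $1\le j\le k$ is nonzero. After a rotation of $y$ we therefore have $|\partial_1^jP_\nu|\ge c>0$ on a ball $U$ about $0$, for all $\nu$ near $\nu_0$.

For fixed $\nu_0$, finitely many such patches cover $\partial\Omega$, and the sphere is compact. By a partition of unity it therefore suffices to bound $G=\psi e^{iLP_\nu}$ in $H^{-1/2}(\R^{d-1})$, for a fixed $\psi\in C_c^\infty(U)$.

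Write $y=(y_1,y'')$, and let $\widetilde G(\tau,y'')$ be the Fourier transform of $G$ in $y_1$. If $|\tau|\le cL/2$, the $j$-th derivative in $y_1$ of the phase $P_\nu-\tau y_1/L$ has modulus at least $c/2$. Then $|\widetilde G|\le CL^{-1/k}$ by \eqref{est_vdC}. Using Plancherel's theorem for the remaining $\tau$, we find
\[
\norm G_{H^{-1/2}}^2\le C\iint\frac{|\widetilde G(\tau,y'')|^2}{1+|\tau|}\,d\tau\,dy''\le CL^{-2/k}\ln L+CL^{-1}\norm G_{L^2}^2.
\]
Since $k\ge2$, this is the claim.
\end{proof}

\section{Boundary layers in half-spaces}\label{sec_half}

In this section $A$ is any admissible coefficient and $n$ is any unit vector.

\subsection{The lifted problem}
For a vector $V$ and a matrix $Q$ depending on $(\theta,t)\in\T^d\times[0,\infty)$, put
\[
D_nV=\nabla_\theta V-\partial_tV\otimes n,\qquad D_n\cdot Q=\dv_\theta Q-(\partial_tQ)n.
\]
These are the gradient and divergence in $y$ after the substitution $(\theta,t)\mapsto(\theta+y,-y\cdot n)$. We write $V(t)=V(\cdot,t)$. Given $\phi\in C^\infty(\T^d;\R^m)$, consider
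\begin{equation}\label{eq_V}
D_n\cdot\big(A(\theta)D_nV\big)=0\quad\text{for }t>0,\qquad V(0)=\phi.
\end{equation}

Derivatives in $\theta$ will be handled by \emph{doubling} the system. Let $\partial$ be either a difference quotient, $\partial Q=|h|^{-1}(Q(\cdot+h)-Q)$, or a partial derivative in $\theta$, in which case we set $h=0$. With $\eta=\lambda/(1+\Lip A)$, define
\begin{equation}\label{eq_double}
\widetilde A=\begin{pmatrix}A&0\\ \eta\,\partial A&A(\cdot+h)\end{pmatrix},\qquad\text{so that}\qquad
\widetilde A\begin{pmatrix}Q\\ \eta\,\partial Q\end{pmatrix}=\begin{pmatrix}AQ\\ \eta\,\partial(AQ)\end{pmatrix}.
\end{equation}
The operator norm of $\eta\,\partial A$ is at most $\lambda$. Hence $\widetilde A$ is admissible, with $2m$ unknowns and lower ellipticity constant $\lambda/2$. Its derivatives are bounded uniformly in $h$.

\begin{lemma}\label{lem_lift}
Problem \eqref{eq_V} has a unique bounded solution $V=S_n\phi\in C^\infty(\T^d\times[0,\infty))$. For $j\ge0$ and $t>0$,
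\begin{equation}\label{est_V}
\norm{V(t)}_{C^j}+t\norm{D_nV(t)}_{C^j}\le C\norm\phi_{C^j},\qquad\norm{D_nV(t)}_{C^j}\le C\norm\phi_{C^{j+2}}.
\end{equation}
Moreover, let $\ell_\xi=|\xi-(\xi\cdot n)n|$. For every constant vector $c$,
\begin{equation}\label{est_mode}
\norm{D_nS_n(ce_\xi)(t)}_\infty\le C|c|\,t^{-1}\min\{1,(\ell_\xi t)^{1/2}\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $H=\{y\cdot n<0\}$. For $\theta\in\T^d$, let $v(\theta,\cdot)$ be the bounded solution of
\begin{equation}\label{eq_v}
\dv_y\big(A(\theta+y)\nabla_yv\big)=0\quad\text{in }H,\qquad v=\phi(\theta+y)\quad\text{on }\partial H.
\end{equation}
By Lemma \ref{lem_half},
\begin{equation}\label{est_v}
|v|+|y\cdot n|\,|\nabla_yv|\le C\norm\phi_\infty,\qquad|\nabla_y^lv|\le C\norm\phi_{C^{l+1}}.
\end{equation}
Let $\partial$ be a difference quotient in $\theta$. By \eqref{eq_double}, the pair $(v,\eta\,\partial v)$ is the bounded solution of \eqref{eq_v} with coefficient $\widetilde A$ and data $(\phi,\eta\,\partial\phi)$. So it too obeys \eqref{est_v}, uniformly in $h$. Iterating, we see that all $j$-fold difference quotients of $v$ in $\theta$ obey \eqref{est_v}, with $j$ more derivatives on $\phi$. Hence $v$ is smooth on $\T^d\times\overline H$, and its $\theta$-derivatives of order $j$ satisfy the same bounds.

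By uniqueness, $v(\theta+\tau,y)=v(\theta,y+\tau)$ whenever $\tau\perp n$. Therefore $V(\theta,t):=v(\theta+tn,-tn)$ satisfies
\[
v(\theta,y)=V(\theta+y,-y\cdot n),\qquad D_nV(\theta,t)=(\nabla_yv)(\theta+tn,-tn).
\]
This gives \eqref{eq_V} and \eqref{est_V}. Conversely, any bounded smooth solution of \eqref{eq_V} produces a bounded solution of \eqref{eq_v} by the first formula, which proves uniqueness.

For $\phi=ce_\xi$, the boundary values $g$ in \eqref{eq_v} satisfy $|g(y')-g(y'')|\le|c|\min\{2,2\pi\ell_\xi|y'-y''|\}$. So \eqref{est_mode} is Lemma \ref{lem_half} with $\beta=0$ and $\beta=1/2$.
\end{proof}

Since $\partial_tV=(\nabla_\theta V-D_nV)n$, we also have
\begin{equation}\label{est_dtV}
\norm{\partial_tV(t)}_{C^j}\le C\norm\phi_{C^{j+2}}.
\end{equation}
The coefficients in \eqref{eq_V} do not depend on $t$. By uniqueness, $\partial_tV=S_n[\partial_tV(0)]$ and $V(t+\cdot)=S_n[V(t)]$. The first identity and \eqref{est_V} give
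\begin{equation}\label{est_all}
|V|+|\partial_tV|+(1+t)\big(|D_nV|+|D_n\partial_tV|\big)\le C\norm\phi_{C^4}.
\end{equation}
The second leads to the main point of the paper.

\begin{lemma}\label{lem_key}
For $V=S_n\phi$ we have, uniformly in $n\in\bS^{d-1}$,
\[
\int_0^\infty\norm{D_nV(t)}_\infty\,dt\le C\norm\phi_{C^{d+1}}.
\]
\end{lemma}

\begin{proof}
Normalize $\norm\phi_{C^{d+1}}=1$ and write $V(t)=\sum_\xi c_\xi(t)e_\xi$. The matrices $D_nV$ and $\nabla_\theta V$ agree on $n^\perp$. Hence the $\xi$-th Fourier coefficient of $D_nV(t)$ has norm at least $2\pi\ell_\xi|c_\xi(t)|$. The first estimate in \eqref{est_V}, with $j=d+1$, now gives
\[
|c_\xi(t)|\le C(1+|\xi|)^{-d-1}\min\{1,(\ell_\xi t)^{-1}\}.
\]
Since $V(t+\cdot)=S_n[V(t)]$, we have $D_nV(2t)=\sum_\xi D_nS_n\big(c_\xi(t)e_\xi\big)(t)$; termwise application is justified by \eqref{est_V}. By \eqref{est_mode}, the terms with $\ell_\xi=0$ vanish, and
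\[
\norm{D_nV(2t)}_\infty\le\frac Ct\sum_{\ell_\xi\ne0}(1+|\xi|)^{-d-1}\min\{(\ell_\xi t)^{1/2},(\ell_\xi t)^{-1}\}.
\]
It remains to note that $\int_0^\infty\min\{(\ell t)^{1/2},(\ell t)^{-1}\}\,dt/t=3$ for every $\ell>0$.
\end{proof}

\subsection{Dependence on the normal}
The Dirichlet-to-Neumann map of \eqref{eq_V} is
\[
\Lambda_n\phi=\big(A\,D_nS_n\phi\big)(0)\,n\in C^\infty(\T^d;\R^m).
\]
We write $S_n^*$ and $\Lambda_n^*$ for the operators associated with $A^*$.

\begin{proposition}\label{prop_Lip}
For every $\phi\in C^\infty(\T^d;\R^m)$ and $j\ge0$ there is a constant $C$ such that
\[
\norm{\Lambda_n\phi-\Lambda_{n'}\phi}_{C^j(\T^d)}\le C|n-n'|\qquad\text{for all }n,n'\in\bS^{d-1}.
\]
\end{proposition}

\begin{proof}
Let $V=S_n\phi$, and let $Z$ be smooth and bounded, with bounded first derivatives. Integrate by parts on $\T^d\times(0,T)$. The term at $t=T$ is $O(1/T)$ by \eqref{est_V}, so
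\begin{equation}\label{eq_Green}
\int_{\T^d}\Lambda_n\phi\cdot Z(0)=\int_0^\infty\!\!\int_{\T^d}AD_nV\cdot D_nZ.
\end{equation}
The right side converges absolutely by Lemma \ref{lem_key}. Taking $Z=S_n^*\psi$ and using \eqref{eq_Green} also for $A^*$, we get $\int\Lambda_n\phi\cdot\psi=\int\phi\cdot\Lambda_n^*\psi$ for every $n$ and every smooth $\psi$.

Now take $Z=S_{n'}^*\psi$. Formula \eqref{eq_Green} for $A^*$ and $n'$, tested with $V$, gives
\[
\int_{\T^d}\Lambda_{n'}\phi\cdot\psi=\int_{\T^d}\phi\cdot\Lambda_{n'}^*\psi=\int_0^\infty\!\!\int_{\T^d}AD_{n'}V\cdot D_{n'}Z.
\]
Subtract this from \eqref{eq_Green}. The function $G=\Lambda_n\phi-\Lambda_{n'}\phi$ then satisfies
\[
\int_{\T^d}G\cdot\psi=\int_0^\infty\!\!\int_{\T^d}\Big(AD_nV\cdot(D_n-D_{n'})Z+A(D_n-D_{n'})V\cdot D_{n'}Z\Big).
\]
Here $(D_n-D_{n'})W=\partial_tW\otimes(n'-n)$. By \eqref{est_dtV} and Lemma \ref{lem_key}, applied to both $V$ and $Z$, the right side is at most $C|n-n'|\norm\phi_{C^{d+1}}\norm\psi_{C^{d+1}}$. In particular, the Fourier coefficients of $G$ satisfy
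\begin{equation}\label{est_G}
|\widehat G(\xi)|\le C_{A,\phi}\,|n-n'|\,(1+|\xi|)^{d+1}.
\end{equation}

This holds for every admissible system, always with the exponent $d+1$. Double the system, with $\partial$ a partial derivative. By \eqref{eq_double} and uniqueness, the data $(\phi,\eta\,\partial\phi)$ have the solution $(V,\eta\,\partial V)$, and their Dirichlet-to-Neumann image is $(\Lambda_n\phi,\eta\,\partial\Lambda_n\phi)$. So \eqref{est_G} holds for $\partial G$, and by iteration for every derivative of $G$. Thus $|\widehat G(\xi)|\le C_N|n-n'|(1+|\xi|)^{-N}$ for all $N$, which proves the proposition.
\end{proof}

\section{Proof of the main theorem}\label{sec_proof}

For $n\in\bS^{d-1}$, the map $w\mapsto[\widehat A^*(w\otimes n)]n$ is invertible on $\R^m$ by ellipticity, and it depends smoothly on $n$. We may therefore define an $m\times m$ matrix $\omega(n,\theta)$ by
\begin{equation}\label{eq_omega}
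\omega(n,\theta)^T\,[\widehat A^*(w\otimes n)]n=\sum_a(w\otimes n)_a\big(B_a(\theta)n-\Lambda_n^*\chi_a(\theta)\big)\qquad(w\in\R^m),
\end{equation}
where $(w\otimes n)_a$ are the coordinates in the basis $E_a$. Expand in Fourier series and set
\begin{equation}\label{eq_barf}
\omega(n(x),\theta)f(x,\theta)=\sum_{\xi\in\Z^d}g_\xi(x)e_\xi(\theta),\qquad
\bar f(x):=g_0(x)=\int_{\T^d}\omega(n(x),\theta)f(x,\theta)\,d\theta.
\end{equation}
This is the formula of \cite{AKMP,Z} in different notation. By Proposition \ref{prop_Lip}, the map $n\mapsto\omega(n,\cdot)$ is Lipschitz into every $C^j(\T^d)$. Hence
\begin{equation}\label{est_gxi}
\norm{g_\xi}_{W^{1,\infty}(\partial\Omega)}\le C_N(1+|\xi|)^{-N}\qquad\text{for all }N.
\end{equation}
In particular $\bar f$ is Lipschitz, and \eqref{eq_u0} has a unique solution $u_0\in H^1(\Omega)$.

\begin{proof}[Proof of Theorem \ref{thm_general}]
By \eqref{est_ue} we may assume that $\e$ is small. Let $F\in C_c^\infty(\Omega;\R^m)$ with $\norm F_{L^2}=1$, and solve
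\[
-\dv(\widehat A^*\nabla z)=F\quad\text{in }\Omega,\qquad z=0\quad\text{on }\partial\Omega.
\]
Then $z$ is smooth on $\overline\Omega$ and $\norm z_{H^2}\le C$. Write $\nabla z=z_aE_a$, with summation over $a$ from now on, and put $\partial_\nu z=(\widehat A^*\nabla z)n$ on $\partial\Omega$. Green's formula gives
\begin{equation}\label{eq_dual0}
\int_\Omega u_0\cdot F=-\int_{\partial\Omega}\bar f\cdot\partial_\nu z.
\end{equation}
We look for the analogous formula for $u_\e$. All interior errors will be controlled by
\begin{equation}\label{est_K}
K=\frac{\e|\nabla^2z|+\sqrt\e\,|\nabla z|}{\e+\rho},\qquad\text{which satisfies}\qquad\int_\Omega K\le C\sqrt\e\,\ln(1/\e).
\end{equation}
For the first term of $K$, use Cauchy--Schwarz and $\int_\Omega(\e+\rho)^{-2}\le C/\e$. For the second, use the coarea formula and the trace bound $\int_{\{\rho=s\}}|\nabla z|\le C$, valid for small $s\ge0$.

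\smallskip
\textbf{Step 1: the test function.}
Let $r=\sqrt\e$. Choose balls $B(x_j,r)$ with $x_j\in\partial\Omega$ and bounded overlap, and functions $\varphi_j\in C_c^\infty(B(x_j,r))$ with $0\le\varphi_j\le1$, $|\nabla\varphi_j|\le C/r$ and $\sum_j\varphi_j=1$ on $\partial\Omega$. Put $n_j=n(x_j)$. On $B(x_j,r)\cap\overline\Omega$ the function $\rho$ is smooth, and $|\nabla\rho+n_j|\le Cr$.

For a function $W(\theta,t)$, write $W^\e(x)=W(x/\e,\rho(x)/\e)$. The chain rule gives, for vectors $W$ and matrices $Y$,
\begin{equation}\label{eq_chain}
\begin{aligned}
\e\nabla(W^\e)&=(D_{n_j}W)^\e+(\partial_tW)^\e\otimes(\nabla\rho+n_j),\\
\e\dv(Y^\e)&=(D_{n_j}\cdot Y)^\e+(\partial_tY)^\e(\nabla\rho+n_j).
\end{aligned}
\end{equation}
Let $V_{ja}=S_{n_j}^*\chi_a$ and $Y_{ja}=A^*D_{n_j}V_{ja}$. Then $D_{n_j}\cdot Y_{ja}=0$, and by \eqref{est_all},
\begin{equation}\label{est_VY}
|V_{ja}^\e|+|(\partial_tV_{ja})^\e|\le C,\qquad|Y_{ja}^\e|+|(\partial_tY_{ja})^\e|\le\frac{C\e}{\e+\rho}.
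\end{equation}
The function
\[
z_\e=z+\e\Big(\chi_a^\e-\sum_j\varphi_jV_{ja}^\e\Big)z_a
\]
vanishes on $\partial\Omega$, because $V_{ja}(0)=\chi_a$. By \eqref{eq_chain} and \eqref{est_VY},
\[
A^*(x/\e)\nabla z_\e=Q+R,\qquad Q=\Big(B_a^\e-\sum_j\varphi_jY_{ja}^\e\Big)z_a,\qquad|R|\le C\e|\nabla^2z|+C\Big(r+\frac\e r\Big)|\nabla z|.
\]
Thus $|\nabla u_\e||R|\le CK$ by \eqref{est_ue}. Testing \eqref{eq_ue} with $z_\e$ and integrating by parts, we obtain
\begin{equation}\label{eq_test}
\int_\Omega u_\e\cdot\dv Q=\int_{\partial\Omega}f(x,x/\e)\cdot Qn+O\Big(\int_\Omega K\Big).
\end{equation}

\smallskip
\textbf{Step 2: the interior term.}
By \eqref{eq_chain}, \eqref{est_VY} and $D_{n_j}\cdot Y_{ja}=0$,
\[
\Big|\dv\sum_j\varphi_jY_{ja}^\e z_a\Big|\le\frac{C\e}{\e+\rho}\Big(\frac r\e|\nabla z|+\frac1r|\nabla z|+|\nabla^2z|\Big)\le CK.
\]
Since $\dv B_a=0$ and $(\widehat A^*E_a)\nabla z_a=-F$, we have $\dv(B_a^\e z_a)=-F+J$, where by \eqref{eq_flux}
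\[
J=(B_a^\e-\widehat A^*E_a)\nabla z_a=\e\sum_{l,i}\partial_l\big(b_{a,li}^\e\,\partial_iz_a\big).
\]
Let $\zeta=\min\{1,\rho/\e\}$. The first expression for $J$ gives $|(1-\zeta)u_\e\cdot J|\le CK$. The second, with an integration by parts and \eqref{est_ue}, gives
\[
\Big|\int_\Omega\zeta u_\e\cdot J\Big|\le C\e\int_\Omega|\nabla(\zeta u_\e)|\,|\nabla^2z|\le C\int_\Omega K.
\]
Hence the left side of \eqref{eq_test} equals $-\int_\Omega u_\e\cdot F+O(\int_\Omega K)$.

\smallskip
\textbf{Step 3: the boundary term.}
Let $x\in\partial\Omega\cap B(x_j,r)$ and $n=n(x)$. Then $|n-n_j|\le Cr$. Since $Y_{ja}(0)n_j=\Lambda_{n_j}^*\chi_a$, Proposition \ref{prop_Lip} gives $\norm{Y_{ja}(0)n-\Lambda_n^*\chi_a}_\infty\le Cr$. Moreover $\nabla z(x)=w\otimes n$ for some $w\in\R^m$, because $z$ vanishes on $\partial\Omega$. By \eqref{eq_omega}, therefore,
\[
Qn=\omega(n(x),x/\e)^T\,\partial_\nu z+O(\sqrt\e\,|\nabla z|)\qquad\text{on }\partial\Omega.
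\]
Together with \eqref{est_K}, \eqref{eq_test} and Step 2, this yields
\[
\int_\Omega u_\e\cdot F=-\int_{\partial\Omega}\omega(n(x),x/\e)f(x,x/\e)\cdot\partial_\nu z+O\big(\sqrt\e\,\ln(1/\e)\big).
\]
Subtracting \eqref{eq_dual0} and inserting \eqref{eq_barf}, we arrive at
\[
\Big|\int_\Omega(u_\e-u_0)\cdot F\Big|\le C\sqrt\e\,\ln(1/\e)+\sum_{\xi\ne0}\norm{e_\xi(\cdot/\e)}_{H^{-1/2}(\partial\Omega)}\norm{g_\xi\cdot\partial_\nu z}_{H^{1/2}(\partial\Omega)}.
\]
The trace theorem gives $\norm{\partial_\nu z}_{H^{1/2}}\le C$, and Lipschitz functions are multipliers on $H^{1/2}$. By \eqref{est_gxi}, the last factor is thus at most $C_N|\xi|^{-N}$. Taking the supremum over $F$ proves \eqref{est_general}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Proposition \ref{prop_osc}, with $L=2\pi|\xi|/\e$, gives
\[
\norm{e_\xi(\cdot/\e)}_{H^{-1/2}(\partial\Omega)}\le C\e^{1/k}(\ln(1/\e))^{1/2}\qquad\text{for all }\xi\ne0.
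\]
Insert this in \eqref{est_general} with $N=d+1$, and recall that $k\ge2$.
\end{proof}

\begin{remark}\label{rmk_sharp}
The exponent $1/k$ cannot be increased. Suppose that $\partial\Omega$ coincides near the origin with $\{x_d=x_1^k\}$; there are planar domains of type $k$ with this property for every $k$. Take $m=1$, $A=I$ and $f=b(x)\cos2\pi\theta_d$, where $b\ge0$ is supported near the origin and $b(0)>0$. Then $\omega=1$ and $u_0=0$. Let $-\Delta z=1$ in $\Omega$ with $z=0$ on $\partial\Omega$. By Hopf's lemma $|\nabla z|>0$ on $\partial\Omega$, so
\[
\int_\Omega u_\e=\int_{\partial\Omega}f(x,x/\e)|\nabla z|\,d\sigma=\int_\R\Psi(s)\cos(2\pi s^k/\e)\,ds
\]
for some $\Psi\in C_c^\infty(\R)$ with $\Psi(0)>0$. By stationary phase \cite[VIII.1]{Stein}, this equals $(c_k\Psi(0)+o(1))\e^{1/k}$, where $c_k=\int_\R\cos(2\pi s^k)\,ds>0$. Hence $\norm{u_\e-u_0}_{L^2}\ge c\,\e^{1/k}$ for small $\e$. We do not claim that the logarithm in Theorem \ref{thm_main} is optimal.

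Strictly convex domains are of type $2$, so for them we obtain $\e^{1/2}\ln(1/\e)$ in every dimension. For $d=2$ this is better than the rate $\e^{1/4}$, which is described as optimal in \cite{AKMP,Z} with reference to \cite{ASS}. There is no conflict with \cite{ASS}: its $L^2$ lower bound has order $\e^{1/2}$, and its upper bound $\e^{1/4}$ comes from interpolating between $L^1$ and $L^\infty$.
\end{remark}

\begin{remark}\label{rmk_Dioph}
Fix $\mu>0$, and for $x\in\partial\Omega$ put $T_\xi=\xi-(\xi\cdot n(x))n(x)$ and $\varkappa(x)=\inf_{\xi\ne0}|\xi|^\mu|T_\xi|$. In \cite[Theorem 1.4]{Z}, the conclusion \eqref{est_Z} is proved with $\gamma=(d-1)/p$ when finite type is replaced by the hypothesis $\varkappa^{-1}\in L^{p,\infty}(\partial\Omega)$. By \eqref{est_alpha}, that result follows from the Lipschitz continuity of $\bar f$ and the estimate
\begin{equation}\label{est_Dioph}
\norm{u_\e-u_0}_{L^2(\Omega)}\le C_s\,\e^{s/4}\qquad\text{for }0<s<\min\{p,2\},
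\end{equation}
which we now prove.

Fix $\xi\ne0$, and write $T=T_\xi$, $E=e_\xi(\cdot/\e)$ and $w=\e/(\e+|T|^2)$. Since $\varkappa^{-s}$ is integrable and $w\le(\e/|T|^2)^{s/2}$, we have $M:=\int_{\partial\Omega}w\le C|\xi|^{\mu s}\e^{s/2}$. The field $T$ is tangential, and $wT\cdot\nabla E=2\pi i(1-w)E$. Therefore, with the surface divergence,
\[
E=G_1+G_2,\qquad G_1=\Big(w-\frac{\dv(wT)}{2\pi i}\Big)E,\qquad G_2=\frac{\dv(wTE)}{2\pi i}.
\]
From $|\nabla T|\le C|\xi|$ we get $|G_1|\le C|\xi|w$. Hence $\norm{G_1}_{L^2}\le C|\xi|M^{1/2}$ and $\norm{G_2}_{L^2}\le C|\xi|$. Also $w^2|T|^2\le\e w$, so $\norm{G_2}_{H^{-1}}\le C(\e M)^{1/2}$. Interpolating for $G_2$, we obtain
\[
\norm E_{H^{-1/2}}\le C|\xi|\big(M^{1/2}+(\e M)^{1/4}\big)\le C|\xi|^{1+\mu}\e^{s/4}.
\]
Now \eqref{est_Dioph} follows from Theorem \ref{thm_general}.
\end{remark}

\end{document}
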